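\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{\indent Theorem}[section]
\newtheorem{lemma}[theorem]{\indent Lemma}
\theoremstyle{definition}
\newtheorem{remark}{\indent Remark}[section]
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathsf{Prob}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\good}{\mathcal{G}}
\newcommand{\event}{\mathcal{E}}
\newcommand{\Proof}[1]{\par\medskip\textbf{Proof of #1.}}

\begin{document}
\title{\textbf{On Linear Probing with Binary Linear Hashing}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let an arbitrary set of binary keys be stored by linear probing in a
table of $M=2^m$ cells, at load $\alpha=1-\varepsilon$, and let the hash
function be a uniformly random affine map over $\mathrm{GF}(2)$.
It is shown that the expected insertion time is bounded by a constant
for all key sets if and only if the (fixed) load is below $1/2$. For the
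worst key set, this time is $\Theta(\log(2/(1-2\alpha)))$ when
$\alpha<1/2$, and $\Theta(\varepsilon^{-2}\log M)$ when
$1/2\le\alpha\le1-M^{-1/4}$. The factor $\log M$ is caused by a small
fraction of the hash functions: for every key set and every load, most
of them give insertion time $O(\varepsilon^{-2})$ with an exponential
tail, construction time $O(M/\varepsilon)$, and longest run
$O(\varepsilon^{-2}\log M)$, as a fully random function does. The upper
bounds carry over to tabulation hashing, with constants that do not
depend on the number of characters.
\end{abstract}

\section{Introduction}

Let $\F=\mathrm{GF}(2)$ and $M=2^m$, where $m\ge1$. Consider a table
whose cells $0,1,\ldots,M-1$ are arranged in a cycle. We identify a cell
with its binary expansion in $\F^m$, where bit $0$ is the least
significant. A \emph{key} is a vector in $\F^u$, and it is hashed to
the cell
\[
h(x)=Ax+b\;,
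\]
where $A\in\F^{m\times u}$ and $b\in\F^m$ are uniform and independent.
We refer to this family as \emph{binary linear hashing}.

Under \emph{linear probing}, a key $x$ is inserted by inspecting the
cells in cyclic order, starting at $h(x)$, and taking the first empty
one. Fix a set $S\subseteq\F^u$ of fewer than $M$ keys before $h$ is
drawn, insert it into an empty table, and write
\[
\alpha=|S|/M \qquad\textrm{and}\qquad \varepsilon=1-\alpha\;.
\]
For a cell $y$, let $T(y)$ be the number of cells from $y$ up to and
including the first empty one. For a fixed key $q\notin S$, the random
variable $T_q=T(h(q))$ is the time needed to insert $q$ or to search
for it.

An \emph{interval} is a set of cyclically consecutive cells. Let $X(I)$
be the number of keys of $S$ that hash into the interval $I$, and let
$P(y)$ be the number of keys that inspect the cell $y$ and move on.
Suppose that $y$ is occupied, and let $I$ be the longest interval of
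occupied cells that ends at $y$. No key enters $I$ from outside, and so
\begin{equation}
\label{eq:run}
X(I)=|I|+P(y)\;.
\end{equation}
Conversely, if some interval $I$ that ends at $y$ satisfies
$X(I)\ge|I|$, then $y$ is occupied. By~(\ref{eq:run}), for every
positive integer $L$,
\begin{equation}
\label{eq:long}
T(y)>L\quad\Longrightarrow\quad
X(I)\ge|I|\ge L\;\textrm{ for some interval } I\ni y\;.
\end{equation}

For a fully random hash function, Knuth~\cite{Knuth} showed that an
insertion takes expected time $O(\varepsilon^{-2})$ and that building
the table takes expected time $O(M/\varepsilon)$. Pittel~\cite{Pittel}
showed that, at a fixed load, the longest run of occupied cells is
likely to have length $O(\varepsilon^{-2}\log M)$.

Carter and Wegman~\cite{CW} proposed random binary matrices as hash
functions, and in the same paper they asked whether the analysis of
universal hashing extends to linear probing (see the discussion
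in~\cite{PPR}). The answer depends on the family. Pagh, Pagh, and
Ru\v{z}i\'c~\cite{PPR} proved that $5$-independence gives constant
expected time, whereas $(ax+b)\bmod p$ can require logarithmic time.
P\v{a}tra\c{s}cu and Thorup~\cite{PT16} proved logarithmic lower bounds
for the multiply-shift scheme and for specially constructed $3$- and
$4$-independent families. They also obtained constant expected time for
simple tabulation with a constant number of characters~\cite{PT12}.
Any universal family suffices if the keys themselves are random
enough~\cite{CMV}.

These results do not decide the case of binary matrices with worst-case
keys. Binary linear hashing is $3$-independent, which gives
$\E\{T_q\}=O(\log M)$ at constant load~\cite{PPR,PT16}, but it is not
$4$-independent. To our knowledge, no better bound was known at any
constant load. Work on this family has concentrated on the heaviest
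bucket. The study by Alon \emph{et al.}~\cite{ADMPT} was followed by the
two-sided bounds of Dhar and Dvir~\cite{DD}, and by the theorem of
Jaber, Kumar, and Zuckerman~\cite{JKZ} that the expected maximum load
has the same order as for a fully random function (see
also~\cite{Bshouty}). Such bounds make the runs logarithmic at small
loads and polylogarithmic at larger ones, but they do not give constant
time for an operation.

In this work, we settle the question for binary linear hashing.
Section~\ref{sec:half} shows that the expected time is constant at every
fixed load below $1/2$. Section~\ref{sec:most} contains our main result:
at every load, most matrices attain the three bounds of Knuth and Pittel
up to constant factors. In Section~\ref{sec:expected} we determine the
order of the worst-case expected time on both sides of the load $1/2$,
which turns out to be a threshold; the key sets that show this are given
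in Appendix~\ref{appendix:lower}. An application to tabulation hashing
is described in Section~\ref{sec:tabulation}.

\section{Tables that are less than half full}
\label{sec:half}

We begin with a tail bound whose exponent increases by one each time the
load is halved. The case $k=2$ gives $\E\{T_q\}=O(1)$ for every fixed
$\alpha<1/2$. Throughout, $L$ denotes a positive integer.

\begin{theorem}
\label{thm:tail}
Let $k$ be a positive integer, let $0<\gamma\le1/2$, and suppose that
$\alpha\le(1-\gamma)2^{1-k}$. For every $q\notin S$,
\[
\Prob\{T_q>L\}\le C_k\,\gamma^{-3k-1}L^{-k}\;,
\]
where $C_k$ depends only on $k$.
\end{theorem}

The following notation will serve in the later sections as well. For
$0\le\ell\le m$, a \emph{block of level $\ell$} is an interval of
$2^\ell$ cells that agree in bits $\ell,\ldots,m-1$. For an integer
$p\ge0$, the \emph{window} $W_p(y)$ consists of the cells at cyclic
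distance less than $2^{p+1}$ from $y$. For $i\ge0$, a window $W_p(y)$
meets at most $5\cdot2^i$ blocks of level $p-i$, and a block of level
$p-i$ meets $W_p(y)$ for at most $5\cdot2^p$ cells $y$.

Given $q\notin S$ and an \emph{offset} $d\in\F^m$, define
\[
X_{\ell,d}=\bigl|\{x\in S\,:\,
\textrm{$A(x+q)$ and $d$ agree in bits $\ell,\ldots,m-1$}\}\bigr|\;.
\]
This is the number of keys that hash into the block of level $\ell$
containing the vector $h(q)+d$. It depends only on $A$, which is
independent of $h(q)$. Hence, after conditioning on $h(q)$, the blocks
that meet $W_p(h(q))$ correspond to fixed offsets, and $A$ is still
uniform. The vectors $x+q$, for $x\in S$, are distinct and nonzero, so
their images under $A$ are uniform and pairwise independent. Thus,
\begin{equation}
\label{eq:variance}
\E\{X_{\ell,d}\}=\alpha2^\ell
\qquad\textrm{and}\qquad
\mathsf{Var}\{X_{\ell,d}\}\le\alpha2^\ell\;.
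\end{equation}

Revealing one row of $A$ can at most double the conditional mean of
$X_{\ell,d}$. To exceed the mean by a factor above $2^{k-1}$ therefore
takes $k$ separate deviations. The next lemma expresses this by a
stopping-time argument of the Hoffmann-J{\o}rgensen type.

\begin{lemma}
\label{lemma:doubling}
Let $Y$ be a set of nonzero vectors in $\F^u$, fix
$d_1,\ldots,d_r\in\F$, and let $a_1,\ldots,a_r\in\F^u$ be uniform and
independent. Let $Z$ be the number of $x\in Y$ such that
$a_j\cdot x=d_j$ for all $j$. For every positive $\mu\ge2^{-r}|Y|$,
every $\eta>0$, and every positive integer $k$,
\[
\Prob\bigl\{Z\ge2^{k-1}(1+\eta)^k\mu\bigr\}\le(\eta^2\mu)^{-k}\;.
\]
\end{lemma}

\textbf{Proof.}
Let $Z_j$ be $2^{j-r}$ times the number of $x\in Y$ that satisfy the
first $j$ equations. This is a martingale with $Z_0\le\mu$, $Z_r=Z$,
and $Z_j\le2Z_{j-1}$. By pairwise independence,
$\mathsf{Var}\{Z\}\le\mu$. Let $\sigma$ be the first index for which
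$Z_\sigma\ge(1+\eta)\mu$. By Kolmogorov's maximal inequality, $\sigma$
exists with probability at most $1/(\eta^2\mu)$. The event in the lemma
implies that $\sigma$ exists, which proves the case $k=1$.

For $k>1$, condition on $\sigma$ and on $a_1,\ldots,a_\sigma$. Since
$\sigma\ge1$, we have $Z_\sigma\le\mu'$, where $\mu'=2(1+\eta)\mu$.
Apply the lemma inductively, with $k-1$ and $\mu'$, to the surviving
vectors and the remaining $r-\sigma\ge0$ equations. As
\[
2^{k-2}(1+\eta)^{k-1}\mu'=2^{k-1}(1+\eta)^k\mu\;,
\]
the conditional probability of the event is at most
$(\eta^2\mu')^{1-k}\le(\eta^2\mu)^{1-k}$.\qed

\Proof{Theorem~\ref{thm:tail}}
By taking $C_k\ge32^k$ we can assume that $L\ge32/\gamma$. Suppose that
$T_q>L$, let $I\ni h(q)$ be as in~(\ref{eq:long}), and put
$p=\lfloor\log_2|I|\rfloor$. Then $2^p>L/2$ and
$I\subseteq W_p(h(q))$. Let $\ell$ be the integer for which
$\gamma2^p/16<2^\ell\le\gamma2^p/8$; it satisfies $0\le\ell\le m$. The
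blocks of level $\ell$ that meet $I$ have at most $(1+\gamma/4)|I|$
cells in total. So one of them receives at least $2^\ell/(1+\gamma/4)$
keys.

For a fixed $p$, apply Lemma~\ref{lemma:doubling} to $Y=S+q$ and
$Z=X_{\ell,d}$, with $\mu=(1-\gamma)2^{1-k+\ell}$ and
$\eta=\gamma/(2k)$. Here
\[
2^{k-1}(1+\eta)^k\mu\le e^{-\gamma/2}2^\ell\le\frac{2^\ell}{1+\gamma/4}
\qquad\textrm{and}\qquad
\eta^2\mu\ge\frac{\gamma^32^p}{64k^22^k}\;.
\]
At most $80/\gamma$ blocks of level $\ell$ meet $W_p(h(q))$. Therefore,
\[
\Prob\{T_q>L\}\le\sum_{p\,:\,2^p>L/2}\frac{80}{\gamma}
\Bigl(\frac{64k^22^k}{\gamma^32^p}\Bigr)^k\;,
\]
and summing the geometric series gives the theorem.\qed

\section{Most matrices are good at every load}
\label{sec:most}

We now allow any load. One small set of matrices, which depends on $S$
but not on the query key, can be discarded so that the tail of $T_q$
becomes exponential.

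\begin{theorem}
\label{thm:most}
There are absolute constants $C,c>0$ with the following property. For
every $S$ and every $\delta\in(0,1)$ there is a set
$\good\subseteq\F^{m\times u}$ such that
$\Prob\{A\in\good\}\ge1-\delta$ and:
\begin{itemize}
\item[\textup{(i)}] For every $q\notin S$ and every $L$,
\[
\Prob\{T_q>L\textrm{ and }A\in\good\}\le Ce^{-c\delta\varepsilon^2L}\;.
\]
\item[\textup{(ii)}] For every $A\in\good$, every $b$, and every $L$,
at most $CMe^{-c\delta\varepsilon^2L}$ cells $y$ have $T(y)>L$.
\item[\textup{(iii)}] For every $A\in\good$ and every $b$, inserting $S$
in any order takes at most $CM/(\delta\varepsilon)$ probes.
\end{itemize}
\end{theorem}
\noindent
(For $\delta\le1/2$, part~(i) gives
$\E\{T_q\mid A\in\good\}=O(1/(\delta\varepsilon^2))$. By part~(ii), every
run has length $O(m/(\delta\varepsilon^2))$ when $A\in\good$.)

The proof rests on three lemmas. We state them, derive the theorem, and
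then prove them. We assume that $S$ is nonempty.

The first lemma passes from intervals to blocks, by a dyadic
decomposition with geometrically decreasing thresholds as
in~\cite{PT12}. Define the \emph{excess} of an interval by
$D(I)=X(I)-\alpha|I|$, and write $D_{\ell,d}=X_{\ell,d}-\alpha2^\ell$.
A cell is \emph{$p$-heavy} if it lies in an interval $I$ such that
$|I|<2^{p+1}$ and $D(I)\ge\varepsilon2^p$. By~(\ref{eq:long}),
\begin{equation}
\label{eq:heavy}
T(y)>L\quad\Longrightarrow\quad
\textrm{$y$ is $p$-heavy for some $p$ with $2^{p+1}>L$}\;.
\end{equation}
Call a pair of nonnegative integers $(p,i)$ \emph{admissible} if
$2^i<8/\varepsilon$ and $0\le p-i\le m$, and let
\[
\Delta_{p,i}=\varepsilon\,2^{p-i/4}/32\;.
\]
We will use the estimate $\sum_{i\ge0}2^{-i/4}<7$.

\begin{lemma}
\label{lemma:blocks}
If $y$ is $p$-heavy, then there are an admissible pair $(p,i)$ and a
block $B$ of level $p-i$ such that $B$ meets $W_p(y)$ and
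$D(B)\ge\Delta_{p,i}$.
\end{lemma}

For the other two lemmas we generate $A$ from a random basis. Put
$w=u+m+1$, and regard $\F^u$ as a subspace of $\F^w$ by appending zeros.
Let $v_1,\ldots,v_w$ be a uniformly random ordered basis of $\F^w$, and
let $V_j$ be the span of $v_1,\ldots,v_j$. Let $\tilde A:\F^w\to\F^m$ be
the linear map that vanishes on $V_{w-m}$ and sends $v_{w-m+1+s}$ to the
unit vector of bit $s$, for $0\le s<m$. Take $A$ to be the restriction
of $\tilde A$ to $\F^u$. We write $\Prob^*$ and $\E^*$ in this model.

By symmetry, $\tilde A$ is a uniform $m\times w$ matrix conditioned on
having rank $m$. The last $m+1$ columns of a uniform matrix have rank
$m$ with probability at least $1/2$, independently of the first $u$
columns. Hence, for every set $\mathcal A$ of matrices,
\begin{equation}
\label{eq:transfer}
\Prob\{A\in\mathcal A\}\le2\,\Prob^*\{A\in\mathcal A\}\;.
\end{equation}

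For $\theta\in(0,1]$ and $0\le j\le w$, put $\mu_j=2^{j-w}|S|$ and
\[
f_j(x)=\exp\bigl(\theta\,(|S\cap(x+V_j)|-\mu_j)\bigr)\;,
\qquad
\Phi_j=2^{-w}\sum_{x\in\F^w}f_j(x)\;.
\]
When $j=w-m+\ell$ we have $\mu_j=\alpha2^\ell$, and the cosets of $V_j$
are the preimages under $x\mapsto\tilde Ax+b$ of the blocks of level
$\ell$. Thus, for every $b$, the number $\Phi_j$ is the average of
$e^{\theta D(B)}$ over those blocks. For $t\ge1$, define the event
\[
\event(\theta,t)=
\bigl\{\ln\Phi_j\le t\theta^2\mu_j\textrm{ for all }0\le j\le w\bigr\}\;.
\]

\begin{lemma}
\label{lemma:potential}
For every $\theta\in(0,1]$, $t\ge1$, and $j$, we have $\Phi_j\ge1$,
\[
\E^*\{\ln\Phi_j\}\le\theta^2\mu_j\;,
\qquad\textrm{and}\qquad
\Prob^*\{\event(\theta,t)\}\ge1-1/t\;.
\]
\end{lemma}

The reason is that adding a random generator squares $\Phi_j$ on
average. For the fraction of the space that a linear code leaves
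uncovered, this is the argument of Goblick~\cite{Goblick} (see
also~\cite{DP}, and~\cite{Blinovskii,MRV} for its iteration along random
generators). Exponential potentials of this kind were used for list
decoding by Guruswami \emph{et al.}~\cite{GHSZ} and for hashing
in~\cite{JKZ}, where inequality~(\ref{eq:square}) below appears. The
potential is an average over all blocks. The third lemma shows that
controlling it along the whole chain $V_0\subset V_1\subset\cdots$ also
controls the blocks around any one key.

\begin{lemma}
\label{lemma:pinned}
For every $q\notin S$, level $\ell$, offset $d$, $\theta\in(0,1]$,
$t\ge1$, and $\Delta>0$,
\[
\Prob^*\{D_{\ell,d}\ge\Delta\textrm{ and }\event(\theta,t)\}
\le4\exp\bigl(t\theta^22^\ell-\theta\Delta\bigr)\;.
\]
\end{lemma}

\Proof{Theorem~\ref{thm:most}}
Let $t=28/\delta$. For each $i\ge0$ with $2^i<8/\varepsilon$, put
\[
t_i=2^{i/4}t
\qquad\textrm{and}\qquad
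\theta_i=\frac{\varepsilon2^{i/2}}{64t}\le1\;,
\]
and let $\event$ be the intersection of the events
$\event(\theta_i,t_i)$. By Lemma~\ref{lemma:potential},
$\Prob^*\{\event\}\ge1-7/t=1-\delta/4$. Define $\good$ to be the set of
matrices $A$ for which $\Prob^*\{\event\mid A\}\ge1/2$. Then
$\Prob^*\{A\notin\good\}\le\delta/2$, and~(\ref{eq:transfer}) gives
$\Prob\{A\notin\good\}\le\delta$.

Write $\Lambda_p=\varepsilon^22^p/(4096t)$. For every admissible pair,
\[
t_i\theta_i^22^{p-i}-\theta_i\Delta_{p,i}=-2^{i/4}\Lambda_p\;.
\]
Since $D_{p-i,d}$ depends only on $A$, we get from~(\ref{eq:transfer}),
the definition of $\good$, and Lemma~\ref{lemma:pinned} that
\begin{align}
\Prob\{D_{p-i,d}\ge\Delta_{p,i}\textrm{ and }A\in\good\}
&\le4\,\Prob^*\{D_{p-i,d}\ge\Delta_{p,i}\textrm{ and }\event\}
\nonumber\\
&\le16\exp(-2^{i/4}\Lambda_p)\;.
\label{eq:oneblock}
\end{align}
Moreover, each $A\in\good$ arises from some basis for which $\event$
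holds. Markov's inequality, applied to the average over the blocks, then
shows that for every $A\in\good$ and every $b$,
\begin{equation}
\label{eq:allblocks}
\frac{|\{B\textrm{ of level }p-i\,:\,D(B)\ge\Delta_{p,i}\}|}{M/2^{p-i}}
\le\exp(-2^{i/4}\Lambda_p)\;.
\end{equation}

We treat two experiments together. In the first, $y=h(q)$, and $\rho$
assigns to a property of $y$ the probability that it holds and
$A\in\good$. In the second, $A\in\good$ and $b$ are fixed, and $\rho$ is
the fraction of cells $y$ with the property. Combine
Lemma~\ref{lemma:blocks} and the window counts of
Section~\ref{sec:half} with~(\ref{eq:oneblock})
or~(\ref{eq:allblocks}), respectively. In both experiments we obtain
\[
\rho\{\textrm{$y$ is $p$-heavy}\}
\le80\sum_{i\ge0}2^i\exp(-2^{i/4}\Lambda_p)\;,
\]
which is $O(e^{-\Lambda_p})$ when $\Lambda_p\ge1$. Since
$\Lambda_{p+1}=2\Lambda_p$, there is an absolute constant $C'\ge e$ such
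that for every real $z>0$,
\begin{equation}
\label{eq:scales}
\rho\{\textrm{$y$ is $p$-heavy for some $p$ with $2^{p+1}>z$}\}
\le C'\exp\Bigl(-\frac{\varepsilon^2z}{8192t}\Bigr)
\end{equation}
(the right-hand side exceeds $1$ when $\varepsilon^2z<8192t$).
Parts~(i) and~(ii) follow from~(\ref{eq:heavy}) and~(\ref{eq:scales}).

For part~(iii), the number of probes equals $|S|+\sum_yP(y)$. If
$P(y)\ge r\ge1$, then the interval in~(\ref{eq:run}) has
$D(I)\ge\varepsilon|I|+r$. So $y$ is $p$-heavy for
$p=\lfloor\log_2(|I|+r/\varepsilon)\rfloor$, and
$2^{p+1}>r/\varepsilon$. By~(\ref{eq:scales}),
\[
\sum_yP(y)\le C'M\sum_{r\ge1}\exp\Bigl(-\frac{\varepsilon r}{8192t}\Bigr)
\le\frac{8192\,C'Mt}{\varepsilon}\;,
\]
as required.\qed

It remains to prove the three lemmas.

\Proof{Lemma~\ref{lemma:blocks}}
Let $I\ni y$ satisfy $|I|<2^{p+1}$ and $D(I)\ge\varepsilon2^p$. Put
$i_0=\min\{p,\lceil\log_2(4/\varepsilon)\rceil\}$ and $\ell_0=p-i_0$.
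Then $2^{i_0}<8/\varepsilon$, and either $\ell_0=0$ or
$2^{\ell_0}\le\varepsilon2^p/4\le D(I)<M$. Let $J$ be the union of the
blocks of level $\ell_0$ that meet $I$. In both cases
$|J\setminus I|\le\varepsilon2^{p-1}$, so that
\[
|J|<3\cdot2^p
\qquad\textrm{and}\qquad
D(J)\ge D(I)-|J\setminus I|\ge\varepsilon2^{p-1}\;.
\]
In particular, $J$ is not the whole table, whose excess is zero.

Among the blocks of level at most $p$ that lie in $J$, the maximal ones
partition $J$. Each of them meets $I\subseteq W_p(y)$ and has level
$p-i$ for some $i\le i_0$, so $(p,i)$ is admissible. There are at most
two of each level. For level $p$ this follows from the size of $J$. If
there were three of a lower level, then the middle one would have both
adjacent blocks of its level inside $J$, and would not be maximal. If
the lemma failed, we would therefore have
\[
D(J)\le2\sum_{i\ge0}\Delta_{p,i}<\frac{7}{16}\,\varepsilon2^p\;,
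\]
which is a contradiction.\qed

\Proof{Lemma~\ref{lemma:potential}}
The average of $\ln f_j$ is zero, so $\Phi_j\ge1$ by Jensen's
inequality. Also,
\[
\Phi_0=e^{-\theta\mu_0}\bigl(1+\mu_0(e^\theta-1)\bigr)
\le\exp\bigl(\mu_0(e^\theta-1-\theta)\bigr)\le\exp(\theta^2\mu_0)\;.
\]
Given $v_1,\ldots,v_j$, the vector $v_{j+1}$ is uniform outside $V_j$,
and
\begin{equation}
\label{eq:product}
f_{j+1}(x)=f_j(x)\,f_j(x+v_{j+1})\;.
\end{equation}
The average of $f_j(x)f_j(x+v)$ over all $x,v\in\F^w$ is $\Phi_j^2$. For
$v\in V_j$, its average over $x$ is the average of $f_j^2$, which is at
least $\Phi_j^2$. Removing these $v$ gives
\begin{equation}
\label{eq:square}
\E^*\{\Phi_{j+1}\mid v_1,\ldots,v_j\}\le\Phi_j^2\;.
\end{equation}
Since the logarithm is concave and $\mu_{j+1}=2\mu_j$, the sequence
$(\ln\Phi_j)/(\theta^2\mu_j)$ is a nonnegative supermartingale whose
initial value is at most $1$. Its expectation is thus at most $1$, and
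by Ville's maximal inequality it ever exceeds $t$ with probability at
most $1/t$.\qed

\Proof{Lemma~\ref{lemma:pinned}}
Put $j=w-m+\ell$ and $z=\sum_{s=\ell}^{m-1}d_s\,v_{w-m+1+s}$, where
$d_s$ is bit $s$ of $d$. Then $e^{\theta D_{\ell,d}}=f_j(q+z)$. By
Markov's inequality, and since $\mu_j\le2^\ell$, it suffices to show
that
\begin{equation}
\label{eq:mgf}
\E^*\{f_j(q+z)\,\mathbf 1_{\event(\theta,t)}\}
\le4\exp(t\theta^2\mu_j)\;.
\end{equation}

Suppose first that $d_\ell,\ldots,d_{m-1}$ are not all zero. Given
$v_1,\ldots,v_j$, the vector $z$ is uniform on $\F^w\setminus V_j$,
because the automorphisms of $\F^w$ that fix $V_j$ pointwise act
transitively on this set. The set is at least half of $\F^w$. So for
every nonnegative function $g$ that is determined by $v_1,\ldots,v_j$,
\begin{equation}
\label{eq:offset}
\E^*\{g(q+z)\mid v_1,\ldots,v_j\}\le2\cdot2^{-w}\sum_{x\in\F^w}g(x)\;.
\end{equation}
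On $\event(\theta,t)$ we have $\Phi_j\le\exp(t\theta^2\mu_j)$, and this
inequality depends only on $v_1,\ldots,v_j$. Taking $g=f_j$
gives~(\ref{eq:mgf}).

Suppose now that $z=0$. By~(\ref{eq:product}), for every $s<j$,
\[
\E^*\{f_{s+1}(q)\mid v_1,\ldots,v_s\}
\le f_s(q)\cdot\frac{\Phi_s}{1-2^{s-w}}\;.
\]
As $q\notin S$, we have $f_0(q)\le1$. It follows by induction that
\[
\E^*\Bigl\{\frac{f_j(q)}{\Phi_0\Phi_1\cdots\Phi_{j-1}}\Bigr\}
\le\prod_{r\ge1}(1-2^{-r})^{-1}<4\;.
\]
On $\event(\theta,t)$, the denominator is at most
$\exp(t\theta^2\sum_{s<j}\mu_s)\le\exp(t\theta^2\mu_j)$, and we again
get~(\ref{eq:mgf}).\qed

\section{Worst-case expected time}
\label{sec:expected}

Let $\tau(\alpha,m)$ be the supremum of $\E\{T_q\}$ over all $u$, all
sets $S\subseteq\F^u$ of size $\alpha M$, and all $q\notin S$. Adding
keys to $S$ cannot decrease $T_q$, so $\tau$ is nondecreasing in
$\alpha$.

\begin{theorem}
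\label{thm:expected}
With absolute implied constants,
\[
\tau(\alpha,m)=
\begin{cases}
\Theta\Bigl(\log\dfrac{2}{1-2\alpha}\Bigr)
&\textrm{if $\alpha<1/2$}\;,\\[2ex]
\Theta\bigl(\varepsilon^{-2}\log M\bigr)
&\textrm{if $1/2\le\alpha\le1-M^{-1/4}$}\;.
\end{cases}
\]
The upper bound $O(\varepsilon^{-2}\log M)$ holds for every $\alpha<1$.
\end{theorem}

We need one more tail bound, with no matrices discarded, together with
matching examples.

\begin{lemma}
\label{lemma:weak}
For every $S$ and every $q\notin S$, we have
$\Prob\{T_q>L\}=O(1/(\varepsilon^2L))$.
\end{lemma}

\begin{lemma}
\label{lemma:lower}
\textup{(i)} If $\alpha\le1/2$, then (reading $1/0$ as $\infty$)
\[
\tau(\alpha,m)\ge\frac1{64}
\Bigl(\min\Bigl\{m-1,\Bigl\lfloor\log_2\frac1{1-2\alpha}\Bigr\rfloor
\Bigr\}-1\Bigr)\;.
\]

\textup{(ii)} If $M^{-1/4}\le\varepsilon\le1/16$, then
$\tau(\alpha,m)\ge2^{-16}m/\varepsilon^2$.

\textup{(iii)} If $1\le k<m$ and $\alpha\ge2^{-k}$, then there are $S$
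of size $\alpha M$ and $q\notin S$ such that
$\Prob\{T_q>L\}\ge2^{-3k-5}L^{-k}$ for every $L\le2^{-k-1}M$.
\end{lemma}

Lemma~\ref{lemma:lower} is proved in Appendix~\ref{appendix:lower}.

\Proof{Theorem~\ref{thm:expected}}
We have $\E\{T_q\}=1+\sum_{L=1}^{M-1}\Prob\{T_q>L\}$, which is
$O(m/\varepsilon^2)$ by Lemma~\ref{lemma:weak}. When $\alpha<1/2$, put
$\gamma=\min\{1/2,1-2\alpha\}$. The terms with $L\le\gamma^{-7}$ sum to
$O(\log(1/\gamma))$ by Lemma~\ref{lemma:weak}, and the others sum to
$O(1)$ by Theorem~\ref{thm:tail} with $k=2$.

For the lower bounds, note that $\tau\ge1$. If $\alpha<1/2$, then
$1-2\alpha\ge2/M$, and Lemma~\ref{lemma:lower}(i) gives the claim. The
same part gives $\tau(1/2,m)\ge(m-2)/64$, which covers the range
$1/16<\varepsilon\le1/2$ by monotonicity. The remaining range is covered
by Lemma~\ref{lemma:lower}(ii).\qed

\Proof{Lemma~\ref{lemma:weak}}
We can assume that $\varepsilon^2L\ge2048$, so that every $p$
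in~(\ref{eq:heavy}) has $\varepsilon^22^p\ge1024$. Condition on $h(q)$,
fix an admissible pair $(p,i)$ with such a $p$, and put
\[
\ell=p-i\;,\qquad j=w-m+\ell\;,\qquad
\Delta=\Delta_{p,i}\;,\qquad\theta=(i+3)/\Delta\;.
\]
Since $1/\varepsilon>2^i/8$, we have $\Delta\ge4\cdot2^{3i/4}\ge i+3$,
and so $\theta\le1$. We bound the probability that one of the at most
$N=5\cdot2^i$ blocks of level $\ell$ meeting $W_p(h(q))$ has excess at
least $\Delta$.

For the block that contains $h(q)$, the probability is at most
$2^\ell/\Delta^2\le\theta^22^\ell$, by~(\ref{eq:variance}) and
Chebyshev's inequality. For each of the other blocks we
apply~(\ref{eq:offset}) to $g=f_j-1-\ln f_j$. This function is
nonnegative and has average $\Phi_j-1$. On a coset whose block has
excess at least $\Delta$, it is at least $e^{i+3}-i-4\ge N$. Hence, given
$v_1,\ldots,v_j$, the probability that some one of these blocks has such
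an excess is at most
\[
\min\{1,\,2(\Phi_j-1)\}\le3\ln\Phi_j\;.
\]
By Lemma~\ref{lemma:potential} and~(\ref{eq:transfer}), these blocks
contribute at most $6\theta^22^\ell$ for a uniform $A$. The total is at
most
\[
7\theta^22^\ell=\frac{7168\,(i+3)^2\,2^{-i/2}}{\varepsilon^22^p}\;.
\]
In view of~(\ref{eq:heavy}) and Lemma~\ref{lemma:blocks}, summing over
$i\ge0$ and over $p$ with $2^{p+1}>L$ completes the proof.\qed

\begin{remark}
By Theorem~\ref{thm:tail} and Lemma~\ref{lemma:lower}(iii), at a fixed
load $\alpha\in[2^{-k},2^{1-k})$ the worst-case value of
$\Prob\{T_q>L\}$ has order exactly $L^{-k}$, for $L\le2^{-k-1}M$. In
particular, the $r$th moment of $T_q$, for a positive integer $r$, is
bounded over all key sets and table sizes if and only if
$\alpha<2^{-r}$.\qed
\end{remark}

We have not determined the order of $\tau(\alpha,m)$ for
$\varepsilon<M^{-1/4}$.

\section{Tabulation hashing}
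\label{sec:tabulation}

In simple tabulation, which goes back to Zobrist~\cite{Zobrist}, a key
is a string $(x_1,\ldots,x_\nu)$ over a finite alphabet $\Sigma$. Its
hash value is
\[
H_1(x_1)+H_2(x_2)+\cdots+H_\nu(x_\nu)\;,
\]
where the tables $H_j:\Sigma\to\F^m$ are uniform and independent. The
analysis of linear probing in~\cite{PT12} treats $\nu$ as a constant, so
the tables must be of size polynomial in the size of the universe.

Represent a string by the vector in $\F^{\nu|\Sigma|}$ that has a $1$ at
the positions $(j,x_j)$ and $0$ elsewhere. This representation is
one-to-one, and tabulation becomes multiplication by a uniform matrix.
Adding a uniform vector $b$ does not change the distribution of the hash
function, since $b$ can be absorbed into $H_1$. None of our bounds
depends on $u$. Therefore, Theorems~\ref{thm:tail} and~\ref{thm:most},
as well as the upper bounds of Theorem~\ref{thm:expected}, hold for
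simple tabulation with constants that are independent of $\nu$ and
$\Sigma$.

When $|\Sigma|=2$, simple tabulation coincides with binary linear
hashing, and the examples of Appendix~\ref{appendix:lower} apply with
$\nu=m+2$. Thus, at a fixed load, the expected insertion time of simple
tabulation is bounded independently of the number of characters exactly
when the load is below $1/2$.

\begin{remark}
A static set can be stored at any load by retrying. Draw $h$, build the
table, and start again if the number of probes or the longest run
exceeds the bound that Theorem~\ref{thm:most} gives for $\delta=1/2$.
Each attempt takes $O(M/\varepsilon)$ probes and succeeds with
probability at least $1/2$. In the resulting table, every search takes
$O(\varepsilon^{-2}\log M)$ probes. For $\alpha\ge1/2$, a search for a
stored key takes $O(1/\varepsilon)$ probes on average.\qed
\end{remark}

\appendix
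\section*{\centering Appendix}

\section{Proof of Lemma~\ref{lemma:lower}}
\label{appendix:lower}

In all three examples $u=m+2$, and $q$ is taken outside a proper
subspace that contains $S$. Then $h(q)$ is uniform and independent of
the restriction of $h$ to that subspace. When an example has fewer than
$\alpha M$ keys, we afterwards add arbitrary keys other than $q$, which
can only increase $T_q$. We will use the bounds
$\prod_{r\ge1}(1-2^{-r})>1/4$ and $\prod_{r\ge2}(1-2^{-r})>1/2$. They
imply that a uniform matrix has full rank with probability above $1/4$,
and above $1/2$ if it is not square.

The \emph{height} of a nonzero vector $\lambda\in\F^m$ is the index of
its lowest nonzero bit. There are $2^{m-p-1}$ vectors of height $p$. For
each of them, both level sets of $y\mapsto\lambda\cdot y$ are unions of
blocks of level $p$.

\Proof{part~(i)}
Let $S$ be any set of size $\alpha M$ in a subspace $U$ of dimension
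$m-1$, take $q\notin U$, and put $\gamma=1-2\alpha$. For a given
$\lambda\ne0$, the matrix $A$ maps $U$ bijectively onto the hyperplane
$\lambda^\perp$ with probability at least $2^{-(m-1)}/4$. These events
are disjoint, so one of them occurs with $\lambda$ of height $p$ with
probability at least $2^{-p-2}$.

In that case, $H=h(U)$ is a union of blocks of level $p$, and all but
$\gamma M/2$ of its $M/2$ cells are occupied. Suppose that
$2\le p\le m-1$ and $\gamma2^p\le1$, and put $L=2^{p-2}$. A cell
$y\in H$ has $T(y)>L$ unless it lies in the last quarter of its block,
or one of the $L$ cells starting at $y$ is an empty cell of $H$. Each
exception accounts for at most $M/8$ cells. So at least $M/4$ cells have
$T(y)>L$, and each such $p$ contributes at least
$2^{-p-2}\cdot2^{p-2}/4=1/64$ to $\E\{T_q\}$.\qed

\Proof{part~(ii)}
Let $s$ be the integer with $2^s\le1/(4\varepsilon)<2^{s+1}$, so that
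$2\le s\le m/4-2$. Obtain $S_0$ by deleting any $2^{s-2}$ points from
\[
\Gamma=\{(x,x',x\cdot x')\,:\,x,x'\in\F^s\}\subseteq\F^{2s+1}\;,
\]
and let $S=S_0\times\F^{m-2s}\subseteq\F^{m+1}$. Then
$|S|=(1-2^{-s-2})M\le\alpha M$. Write $A_0$ and $A_1$ for the
restrictions of $A$ to the factors $\F^{2s+1}$ and $\F^{m-2s}$, and let
$\pi:\F^m\to\F^{m-2s}$ delete the $2s$ lowest bits.

Let $\lambda$ have height $p$, where $3s+2\le p\le m-1$. Consider the
event that the image of $\pi A_1$ is exactly the hyperplane
$(\pi\lambda)^\perp$, and that the linear form
$z\mapsto\lambda\cdot A_0z$ involves the last coordinate of $z$. Its
probability is at least $2^{-(m-2s)}\cdot\frac12\cdot\frac12$. These
events are disjoint, so one of them occurs with $\lambda$ of height $p$
with probability at least $2^{2s-p-3}$.

On this event, the restriction of the linear form to $\Gamma$ is
\[
a\cdot x+a'\cdot x'+x\cdot x'=(x+a')\cdot(x'+a)+a\cdot a'
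\]
for some $a,a'\in\F^s$. It equals $a\cdot a'$ at $2^{2s-1}+2^{s-1}$
points of $\Gamma$, and hence at no fewer than $2^{2s-1}+2^{s-2}$ points
of $S_0$. The map $\pi A_1$ is two-to-one onto its image. So for each
such point $z$, exactly two keys of $\{z\}\times\F^{m-2s}$ hash into
each block of level $2s$ inside
\[
H=\{y\in\F^m\,:\,\lambda\cdot y=a\cdot a'+\lambda\cdot b\}\;.
\]
Every such block thus receives at least $2^{2s}+2^{s-1}$ keys.

Let $y$ lie in the second half of a block $B\subseteq H$ of level $p$,
and let $I$ be the interval from the start of $B$ to $y$. The number $r$
of complete blocks of level $2s$ that precede $y$ in $B$ is at least
$2^{p-1-2s}\ge2^{s+1}$. Therefore,
\[
X(I)\ge r\,(2^{2s}+2^{s-1})\ge(r+1)\,2^{2s}\ge|I|\;,
\]
and $y$ is occupied. The third quarters of the blocks $B$ then consist
of $M/8$ cells with $T(y)>2^{p-2}$. Each $p$ contributes at least
$2^{2s-p-3}\cdot2^{p-2}/8=2^{2s-8}$ to $\E\{T_q\}$. There are
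$m-3s-2\ge m/4$ values of $p$, and $2^{2s}>1/(64\varepsilon^2)$, which
gives the claim.\qed

\begin{remark}
For $\delta=2^{2s-p-4}$, every set of matrices of probability at least
$1-\delta$ contains one for which the event above occurs with height
$p$. For that matrix, the average of $T(y)$ over the cells is at least
$2^{p-5}=\Omega(1/(\delta\varepsilon^2))$. So the factor
$\delta\varepsilon^2$ in Theorem~\ref{thm:most}(ii) has the right order
for these parameters.\qed
\end{remark}

\Proof{part~(iii)}
Let $S$ be a subspace of dimension $m-k$. Let $p$ be the integer with
$2^{p-2}<L\le2^{p-1}$, so that $1\le p\le m-k$. With probability at
least $1/4$, the matrix $A$ is one-to-one on $S$, and its image is then
a uniformly random subspace of dimension $m-k$. This subspace contains
the unit vectors of bits $0,\ldots,p-1$ with probability
\[
\prod_{j=0}^{p-1}\frac{2^{m-k}-2^j}{2^m-2^j}\ge\frac{2^{-kp}}{4}\;.
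\]
In that case, $h(S)$ is a union of fully occupied blocks of level $p$.
Their first halves consist of $2^{-k-1}M$ cells, each with
$T(y)>2^{p-1}\ge L$. Since $2^p<4L$, we conclude that
$\Prob\{T_q>L\}\ge2^{-kp-k-5}\ge2^{-3k-5}L^{-k}$.\qed

\begin{thebibliography}{99}
\bibitem{ADMPT}
\textsc{N. Alon, M. Dietzfelbinger, P.B. Miltersen, E. Petrank,
G. Tardos,} \textsl{Linear hash functions,}
\textit{J. ACM,} 46 (1999), 667--683.
\bibitem{Blinovskii}
\textsc{V.M. Blinovskii,}
\textsl{Covering the Hamming space with sets translated by linear code
vectors,} \textit{Probl.\ Inform.\ Transm.,} 26 (1990), 196--201.
\bibitem{Bshouty}
\textsc{N.H. Bshouty,}
\textsl{A note on second-order expected maximum-load bounds for binary
linear hashing,} arXiv:2605.18335 (2026).
\bibitem{CW}
\textsc{J.L. Carter, M.N. Wegman,}
\textsl{Universal classes of hash functions,}
\textit{J. Comput.\ System Sci.,} 18 (1979), 143--154.
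\bibitem{CMV}
\textsc{K.-M. Chung, M. Mitzenmacher, S. Vadhan,}
\textsl{Why simple hash functions work: exploiting the entropy in a data
stream,} \textit{Theory Comput.,} 9 (2013), 897--945.
\bibitem{DP}
\textsc{P. Delsarte, P. Piret,}
\textsl{Do most binary linear codes achieve the Goblick bound on the
covering radius?,}
\textit{IEEE Trans.\ Inform.\ Theory,} 32 (1986), 826--828.
\bibitem{DD}
\textsc{M. Dhar, Z. Dvir,}
\textsl{Linear hashing with $\ell_\infty$ guarantees and two-sided
Kakeya bounds,}
\textit{Proc.\ 63rd IEEE Symp.\ Found.\ Comput.\ Sci.\ (FOCS~2022).}
\bibitem{Goblick}
\textsc{T.J. Goblick, Jr.,}
\textit{Coding for a discrete information source with a distortion
measure,} Ph.D. dissertation, Massachusetts Institute of Technology,
1962.
\bibitem{GHSZ}
\textsc{V. Guruswami, J. H{\aa}stad, M. Sudan, D. Zuckerman,}
\textsl{Combinatorial bounds for list decoding,}
\textit{IEEE Trans.\ Inform.\ Theory,} 48 (2002), 1021--1034.
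\bibitem{JKZ}
\textsc{M. Jaber, V.M. Kumar, D. Zuckerman,}
\textsl{Linear hashing is optimal,}
\textit{Proc.\ 57th ACM Symp.\ Theory Comput.\ (STOC~2025),} 245--255.
\bibitem{Knuth}
\textsc{D.E. Knuth,}
\textit{The Art of Computer Programming, Vol.~3: Sorting and Searching,}
2nd ed., Addison-Wesley, 1998, \S6.4.
\bibitem{MRV}
\textsc{A. Mazumdar, R.M. Roth, P.O. Vontobel,}
\textsl{On linear balancing sets,} arXiv preprint (2009).
\bibitem{PPR}
\textsc{A. Pagh, R. Pagh, M. Ru\v{z}i\'c,}
\textsl{Linear probing with constant independence,}
\textit{SIAM J. Comput.,} 39 (2009), 1107--1120.
\bibitem{PT12}
\textsc{M. P\v{a}tra\c{s}cu, M. Thorup,}
\textsl{The power of simple tabulation hashing,}
\textit{J. ACM,} 59 (2012), Article~14.
\bibitem{PT16}
\textsc{M. P\v{a}tra\c{s}cu, M. Thorup,}
\textsl{On the $k$-independence required by linear probing and minwise
independence,} \textit{ACM Trans.\ Algorithms,} 12 (2016), Article~8.
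\bibitem{Pittel}
\textsc{B. Pittel,}
\textsl{Linear probing: the probable largest search time grows
logarithmically with the number of records,}
\textit{J. Algorithms,} 8 (1987), 236--249.
\bibitem{Zobrist}
\textsc{A.L. Zobrist,}
\textsl{A new hashing method with application for game playing,}
Technical Report~88, Computer Sciences Department, University of
Wisconsin, Madison, 1970.
\end{thebibliography}
\end{document}
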